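\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title{Blow-up without sign conditions and its failure for the quadratic wave equation in Schwarzschild spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $\Box_{g_S}u=|u|^p$ outside a Schwarzschild black hole, with compactly supported data. Lai and Zhou obtained blow-up for $2\le p\le1+\sqrt2$ and nonnegative data, whereas John's theorem in Minkowski spacetime requires no sign. We examine how far the sign condition can be removed. For all $1<p\le 1+\sqrt2$, the Lai--Zhou lifespan bounds hold for small multiples of every nonzero datum, and every nonzero solution blows up in at least one time direction. For $p=2$, every nonzero radial solution blows up in the future. Our main result is that this is false without symmetry: for $p=2$ there are arbitrarily small nonzero $C_0^\infty$ data whose solution is global and falls entirely into the black hole in finite advanced time. The construction uses infinitely many resonant four-wave interactions.
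\end{abstract}

\noindent\textbf{Keywords}: semilinear wave equations; blow-up; Schwarzschild spacetime; John's theorem; resonant interaction

\noindent\textbf{2010 MSC}: 35L71, 35B44, 58J45

\section{Introduction}

The exterior of a Schwarzschild black hole of mass $M>0$ is $\R\times\Sigma$, $\Sigma=(2M,\infty)\times\Sp$, with the metric
\[
g_S=F\,dt^2-F^{-1}dr^2-r^2d\omega^2,\qquad F=1-\frac{2M}r .
\]
Let $\Delta$ be the Laplacian of $\Sp$ and $r^*=r+2M\ln(r-2M)$. We are concerned with the problem
\begin{equation}\label{main}
\left\{
\begin{aligned}
&\Box_{g_S}u:=F^{-1}u_{tt}-r^{-2}\p_r(r^2F\p_ru)-r^{-2}\Delta u=|u|^p,\\
&u|_{t=0}=\e f,\qquad u_t|_{t=0}=\e g .
\end{aligned}\right.
\end{equation}
The data $(f,g)\in H^1\times L^2$ are real and supported in $\{|r^*|\le R\}$, $R\ge1$. We write $T(\e)$ for the lifespan of the energy solution.

In Minkowski spacetime $\R^{1+3}$, John \cite{John} showed that small solutions are global if $p>1+\sqrt2$. For $1<p<1+\sqrt2$ he proved that \emph{every global solution with compactly supported data is zero}, whatever the size and sign of the data. We refer to this statement as John's theorem. Blow-up at the critical power is due to Schaeffer \cite{Sch}, and sharp lifespan estimates to Lindblad \cite{Lin} and Zhou \cite{Zhou}.

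For \eqref{main}, small data global existence was established by Dafermos and Rodnianski \cite{DR} for radial data and $p>4$, by Blue and Sterbenz \cite{BS} for $p>3$, and by Lindblad et al.\ \cite{LMS} for $p>1+\sqrt2$. The first blow-up result is that of Catania and Georgiev \cite{CG}, whose small data recede from the black hole as $\e\to0$. Lin, Lai and Ming \cite{LLM} treated fixed data and powers $p\le2$. The closest result to ours is that of Lai and Zhou \cite{LZ}: if $2\le p\le1+\sqrt2$ and the data are nonnegative and nontrivial, then
\begin{equation}\label{life}
T(\e)\le
\begin{cases}
C\e^{-\frac{p(p-1)}{1+2p-p^2}},& p<1+\sqrt2,\\
\exp\big(C\e^{-p(p-1)}\big),& p=1+\sqrt2 .
\end{cases}
\end{equation}
The first bound matches the lower bound of Wang \cite{Wang} for smooth data and $2\le p<1+\sqrt2$. Liu and Wang \cite{LW} obtained it on Kerr backgrounds for $1<p<1+\sqrt2$ and a special family of data depending on $\e$.

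All these blow-up theorems assume some positivity of the data. John's argument does not carry over, since it rests on Huygens' principle and on the positivity of the fundamental solution. The purpose of this paper is to find out how much of his theorem survives. We begin with two positive answers.

\begin{thm}\label{t1}
Let $1<p\le1+\sqrt2$ and $(f,g)\ne(0,0)$.

(i) There are $\e_0,C>0$, depending on the data, such that \eqref{life} holds for $0<\e\le\e_0$.

(ii) Let $\e>0$ be arbitrary. If $T(\e)=\infty$, then
\begin{equation}\label{balance}
\e\int_\Sigma g\,r^2dr^*d\omega=-\int_0^\infty\!\!\int_\Sigma|u|^pr^2\,dr\,d\omega\,dt .
\end{equation}
In particular $T(\e)<\infty$ whenever $\int_\Sigma g\,r^2dr^*d\omega\ge0$, and every nonzero solution blows up in the future or in the past.
\end{thm}

\begin{thm}\label{t2}
Let $p=2$ and let $(f,g)\neq(0,0)$ be radial. Then $T(\e)<\infty$ for every $\e>0$.
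\end{thm}

It is tempting to expect that the symmetry in Theorem \ref{t2} is only a convenience. Our main theorem shows that it cannot be dropped, so John's theorem is false in Schwarzschild spacetime for the equation $\Box_{g_S}u=u^2$.

\begin{thm}\label{t3}
Let $p=2$, $N\in\mathbb N$ and $\delta>0$. There are $f,g\in C_0^\infty(\{2M<r<2M+\delta\})$, not both zero, with $C^N$ norms in the variables $(r^*,\omega)$ less than $\delta$, such that \eqref{main} with $\e=1$ has a smooth solution for all $t\ge0$. This solution vanishes outside a strip $v_1\le t+r^*\le v_2$.
\end{thm}

\begin{rem}
Thus the threshold $\e_0$ in Theorem \ref{t1}(i) cannot be removed, and neither can the alternative ``or in the past'' in (ii). The data of Theorem \ref{t3} are not radial, and their solution blows up in the past.
\end{rem}

\begin{rem}
The support in Theorem \ref{t3} is disjoint from the horizon but close to it. We do not know whether it can be placed in a prescribed shell. The gap between \eqref{life} and the lower bound of \cite{Wang} at $p=1+\sqrt2$ is not addressed here.
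\end{rem}

Here is the idea of Theorem \ref{t3}. An ingoing wave emits an outgoing signal, which has to be cancelled exactly. Backscattering by the curvature cancels any finite Taylor jet of this signal at the horizon, but the radial equation is analytic in retarded time and allows nothing more. Non-radial waves are more flexible. When four of them are in resonance, the average of $u^2$ acquires a small term whose dependence on retarded time can be prescribed. We place such interactions in infinitely many thin zones of advanced time. Each zone cancels the error left by its predecessor, and also compensates in advance for the much larger positive contribution of the next zone to $u^2$.

Several tools are borrowed. The test functions for Theorem \ref{t1} are those of \cite{CG,LZ}, which descend from Yordanov and Zhang \cite{YZ}, and the critical case follows the scheme of Ikeda, Sobajima and Wakasa \cite{ISW}. Lemma \ref{linear} is a support theorem of the kind proved by Baskin and Wang \cite{BW} for data $(0,g)$. The construction uses multiphase geometric optics \cite{JMR}, and interactions of several waves as in Kurylev, Lassas and Uhlmann \cite{KLU}. The auxiliary waves play the role of the reference trajectory in Coron's return method \cite{Cor}. The shrinking zones are modelled on \cite{LR}, and smoothing is used as in Nash's iteration \cite{Nash}.

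Section 2 introduces the test functions and a moment identity at the horizon. Section 3 contains upper bounds for the nonlinear term. Theorems \ref{t1} and \ref{t2} are proved in Sections 4 and 5. Section 6 studies a single interaction zone, and Section 7 assembles the zones and proves Theorem \ref{t3}.

\section{Preliminaries}

By scaling we take $2M=1$. Put $x=r^*$, $\xi=t-x$, $v=t+x$, $t_*=t+|x|$, $p'=p/(p-1)$ and $d\mu=Fr^2dt\,dx\,d\omega$. The equation reads
\[
\cP(ru)=Fr|u|^p,\qquad \cP=4\p_\xi\p_v+F(r^{-3}-r^{-2}\Delta).
\]
Since $p\le3$, the standard local theory in $H^1\times L^2$ applies. Solutions are unique in both time directions and are supported in $\Omega=\{t\ge0,\ \xi\ge-R,\ v\ge-R\}$. On any fixed time interval they exist and are $O(\e)$ in $H^1$ when $\e$ is small. If the support of $\Phi\in C^2$ meets $\Omega$ in a compact subset of $\{t<T(\e)\}$, then
\begin{equation}\label{weak}
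\e D[\Phi]+\int|u|^p\,\frac\Phi r\,d\mu=\int ru\,\cP\Phi\,dt\,dx\,d\omega,
\qquad D[\Phi]=\int_{t=0}r(g\Phi-f\Phi_t)\,dx\,d\omega .
\end{equation}

\begin{lem}\label{test}
Let $\lambda>0$ and let $Y$ be a real spherical harmonic of degree $\ell$. There is a function $m(x)$ with $m(-\infty)=1$, $1\le m\le C$ and $0\le m'\le CF$, such that $\Phi_{\lambda,Y}=e^{-\lambda\xi}mY$ solves $\cP\Phi=0$. For $Y=1$ write $m_\lambda$ and $\Phi_\lambda$. Then $m_\lambda\uparrow r$ as $\lambda\downarrow0$, and for $\lambda\le1$
\[
c\min(r,1/\lambda)\le m_\lambda\le\min\big(r,1+1/(2\lambda)\big),\qquad m_\lambda'\le F .
\]
\end{lem}

\begin{proof}
The potential $q_\ell=F(r^{-3}+\ell(\ell+1)r^{-2})$ is positive, integrable and $O(e^x)$ at $-\infty$. We solve $m''+2\lambda m'=q_\ell m$ by iterating
\[
m(x)=1+\int_{-\infty}^x\frac{1-e^{-2\lambda(x-x')}}{2\lambda}\,q_\ell m\,dx',
\qquad m'(x)=\int_{-\infty}^xe^{-2\lambda(x-x')}q_\ell m\,dx'.
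\]
The first kernel is positive, at most $1/(2\lambda)$, and increases to $x-x'$ as $\lambda\downarrow0$. For $\ell=0$ the limiting equation is solved by $r$, and $\int_{-\infty}^xq_0r=F$. This gives the upper bounds and the convergence. For the lower bound, keep only $-1\le x'\le0$ when $x\ge1$.
\end{proof}

Let $\eta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $T$ set
\[
\chi_T=\big[\eta(\xi/T)\,\eta(v/4T)\big]^{2p'},\qquad \Omega_T=\Omega\cap\{T\le t_*\le8T\}.
\]
If $\cP\Phi=0$, then $\cP(\chi\Phi)=4(\chi_\xi\Phi_v+\chi_v\Phi_\xi+\chi_{\xi v}\Phi)$. On the support of $\p_v\chi_T$ in $\Omega$ we have $r\sim T$. Hence, on $\Omega$,
\begin{equation}\label{cut}
|\cP(\chi_T\Phi_{\lambda,Y})|\le CT^{-1}Fe^{-\lambda\xi}\chi_T^{1/p}\mathbf 1_{\Omega_T}.
\end{equation}
For $Y=1$ the constant is uniform in $0\le\lambda\le1$, where $\Phi_0=r$.

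Near the horizon we use the Kruskal coordinates $U=-e^{-\xi/2}$, $V=e^{v/2}$, for which $UV=(1-r)e^r$. Then $\psi=ru$ satisfies
\begin{equation}\label{krus}
\psi_{UV}=-\cA(UV)\psi+e^{-r}r^{-p}|\psi|^p,\qquad \cA=e^{-r}(r^{-4}-r^{-3}\Delta).
\end{equation}
Lagrange inversion gives $1-r=\sum_{k\ge1}k^{k-1}(UV/e)^k/k!$. Therefore $\cA(z)=\sum\cA_iz^i$, where each $\cA_i$ is a polynomial in $-\Delta$ with positive coefficients. The Taylor coefficients in $U$ of a solution of $\psi_{UV}+\cA\psi=E$ obey
\begin{equation}\label{rec}
(n+1)\p_V\psi_{n+1}=-\sum_{i=0}^nV^i\cA_i\psi_{n-i}+E_n .
\end{equation}

\begin{lem}\label{mom}
Suppose that \eqref{rec} holds on $[V_1,V_2]$ and that $\psi_1,\dots,\psi_n$ vanish at both ends. Then
\[
\psi_{n+1}(V_2)-\psi_{n+1}(V_1)=-C_n(-\Delta)\int V^n\psi_0\,dV+\Lambda_nE .
\]
Here $C_n$ is a polynomial with nonnegative coefficients, $C_n(0)>0$, and $\Lambda_nE$ is a fixed linear combination of terms $\Delta^j\int V^lE_i\,dV$ with $i\le n$.
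\end{lem}

\begin{proof}
Let $I_l=\int V^{n-l}\psi_l\,dV$. Up to terms in $E$, integration by parts and \eqref{rec} give
\[
I_l=\frac1{l(n-l+1)}\sum_{i<l}\cA_iI_{l-1-i}\quad(1\le l\le n),\qquad
(n+1)\big[\psi_{n+1}\big]_{V_1}^{V_2}=-\sum_{i\le n}\cA_iI_{n-i}.
\]
All the coefficients are positive, so no cancellation occurs.
\end{proof}

\section{Upper Bounds For The Nonlinear Term}

In this section $1<p\le1+\sqrt2$ and $0<\e\le1$; a larger $\e$ can be absorbed in the data. We assume $T_0\le T<T(\e)/64$, with $T_0$ large and fixed. For $\lambda>0$ put
\[
E_\lambda(T)=\frac1T\int_{\Omega_T}Fr|u|e^{-\lambda\xi}\,dt\,dx\,d\omega .
\]

First apply \eqref{weak} to $r\chi_{8T}$. By \eqref{cut}, H\"older's and Young's inequalities,
\begin{equation}\label{crude}
\int_{\Omega_T}|u|^pd\mu\le CT^4 .
\end{equation}
Next take $r\chi$ as test function, where $\chi=[\eta_1(\xi/T)\eta_2(v/T)]^{2p'}$ equals $1$ on $\Omega_T\cap\{\xi\le T/2\}$ and is supported in $\{\xi\le0.6T,\ 0.8T\le v\le9T\}$. There is no data term, $r\sim T$ on the relevant region, and $|\cP(r\chi)|\le CT^{-1}\chi^{1/p}$. The same inequalities give
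\begin{equation}\label{far}
\int_{\Omega_T\cap\{\xi\le T/2\}}|u|^pd\mu\le CT^{4-2p'}.
\end{equation}
Since $\int_{\Omega_T}Fr^{2-p'}e^{-p'\lambda\xi}\le CT^{3-p'}$, we have
\begin{equation}\label{hol}
E_\lambda(T)^p\le CT^{p-3}\int_{\Omega_T}|u|^pd\mu .
\end{equation}
By \eqref{crude}, the region $\xi\ge T/2$ contributes an exponentially small amount to $E_\lambda$. Using \eqref{far} on the rest, we obtain
\begin{equation}\label{sub}
E_\lambda(T)\le CT^{-\gamma},\qquad\gamma=\frac{1+2p-p^2}{p(p-1)} .
\end{equation}

\begin{lem}\label{blow}
Let $0<a\le1$ and $T_1\ge T_0$, and suppose that $E_\lambda(T)\ge a$ for $T_1\le T<T(\e)/64$. If $p<1+\sqrt2$, then $T(\e)\le C(T_1+a^{-1/\gamma})$. If $p=1+\sqrt2$, then
\[
\ln T(\e)\le C\big(\ln T_1+\e a^{-p}+a^{-p(p-1)}\big).
\]
\end{lem}

\begin{proof}
The first case is \eqref{sub}. Let $p=1+\sqrt2$ and $q=3-p=1/p'$, and put $b=\int_0^1\Phi_\lambda\lambda^{q-1}d\lambda$. Keeping only $\lambda\le(1+t_*)^{-1}$, we see from Lemma \ref{test} that $b\ge cr(1+t_*)^{-q}$ on $\Omega$. By \eqref{cut},
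\[
|\cP(\chi_Tb)|\le CT^{-1}F(1+|\xi|)^{-q}\chi_T^{1/p}\mathbf 1_{\Omega_T}.
\]
Moreover $\int_{\Omega_T}Fr^{2-p'}(1+|\xi|)^{-1}\le CT^{3-p'}\ln T$. With $d\nu=|u|^p(1+t_*)^{-q}d\mu$, the identity \eqref{weak} therefore yields
\[
\int\chi_T\,d\nu\le C\e+C(\ln T)^{1/p'}\Big(\int_{\Omega_T}\chi_T\,d\nu\Big)^{1/p}.
\]
Let $J_k=\nu\{t_*\le8^k\}$. For $T_1\le8^k<T(\e)/64$, this inequality, Young's inequality and \eqref{hol} give
\[
J_k\le C\e+Ck^{1/p'}(J_{k+1}-J_k)^{1/p},\qquad J_k\le Ck,\qquad J_{k+1}-J_k\ge ca^p .
\]
Let $k_1$ be a large multiple of $\ln T_1+\e a^{-p}+a^{-p(p-1)}$, and $z_k=J_k/k$. For $k\ge k_1$ we have $z_k\ge ca^p/2$, and the term $C\e$ can be absorbed. Thus $J_{k+1}\ge J_k+c_1kz_k^p$, and
\[
z_{k+1}\ge z_k+\tfrac12c_1z_k^p-z_k/k\ge z_k+\tfrac14c_1z_k^p .
\]
From a level $z$ the sequence doubles within $Cz^{1-p}$ steps. Since $z_k\le C$, there are at most $Ca^{-p(p-1)}$ steps after $k_1$.
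\end{proof}

\section{Proof For Theorem \ref{t1}}

We start with (ii). If $T(\e)=\infty$, Lemma \ref{blow} shows that $\liminf_{T\to\infty}E_\lambda(T)=0$ for each $\lambda>0$. Apply \eqref{weak} to $\chi_T\Phi_\lambda$ along a suitable sequence of $T$. By \eqref{cut} and monotone convergence,
\[
\e D[\Phi_\lambda]+\int|u|^pr^{-1}\Phi_\lambda\,d\mu=0 .
\]
On $\Omega$ the function $e^{-\lambda R}\Phi_\lambda$ increases to $r$ as $\lambda\downarrow0$, and \eqref{balance} follows. Time reversal changes the sign of $g$, which gives the last assertion.

For (i) we need to know that nonzero linear waves radiate.

\begin{lem}\label{linear}
If $(f,g)\ne(0,0)$, then $D[\Phi_{\lambda,Y}]\ne0$ for some $\lambda>0$ and some $Y$.
\end{lem}

\begin{proof}
Fix $Y$ and assume that $D[\Phi_{\lambda,Y}]=0$ for all $\lambda>0$. Let $\psi(t,x)$ be the $Y$-component of the solution of $\cP\psi=0$ with data $(rf,rg)$. Its Laplace transform $\hat\psi$ in $t$ belongs to $H^1(\R)$, and $(\lambda^2-\p_x^2+q_\ell)\hat\psi$ is the $Y$-component of $r(\lambda f+g)$. The assumption says that the Wronskian of $\hat\psi$ and $e^{\lambda x}m$ vanishes for $x>R$. As $e^{\lambda x}m$ is unbounded, $\hat\psi=0$ there. So $\psi=0$ for $x>R$, $t\ge0$. Finite speed of propagation, with $x$ as the evolution variable, gives $\psi=0$ for $v\ge R$, $t\ge0$.

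For $\xi\ge R$, the function $\psi$ is thus supported in $V_1\le V\le V_2$, where $V_1=e^{-R/2}$ and $V_2=e^{R/2}$. It solves $\p_U\psi=-\int_{V_1}^V\cA\psi\,dV'$, a linear differential equation in $C[V_1,V_2]$ with analytic coefficients. Hence it extends analytically across $U=0$, and all its Taylor coefficients vanish at $V_1$ and $V_2$. By Lemma \ref{mom} all moments of $\psi_0$ vanish, so $\psi=0$ for $\xi\ge R$. Then $\psi=0$ for $t\ge R$, and the $Y$-component of the data is zero.
\end{proof}

Choose $\Psi=\pm\Phi_{\lambda,Y}$ with $D[\Psi]>0$, and let $\Phi=\Psi+\theta\Phi_\kappa$ with $0<\kappa\le\min(1,\lambda/2)$. Since $D[\Phi_\kappa]$ is bounded in $\kappa$, we can fix $\theta>0$ so that $D[\Phi]\ge D[\Psi]/2$ for all such $\kappa$. On $\Omega$,
\[
e^{\kappa\xi}\Phi\ge c\,\theta\min(r,1/\kappa)-Ce^{-\lambda\xi/2}.
\]
For a small fixed $\kappa$, the right side is positive if $r\ge1/\kappa$ or if $\xi$ is large. So $\Phi\ge0$ outside a compact subset of $\Omega$. On that subset $\int|u|^pd\mu=O(\e^p)$. Now \eqref{weak} and \eqref{cut} give
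\[
CE_\kappa(T)\ge\tfrac12\e D[\Psi]-C\e^p\ge c\e
\]
for small $\e$. Lemma \ref{blow} with $a$ a multiple of $\e$ proves \eqref{life}. \qed

\section{Proof For Theorem \ref{t2}}

Let $p=2$ and let $u$ be radial and global. The function $\psi=ru$ is continuous and
\begin{equation}\label{rad}
4\psi_{\xi v}=F(r^{-1}\psi^2-r^{-3}\psi).
\end{equation}

We first show that $\psi=0$ for $v\ge R$. Fix $\xi_0$ and let $n(v)=\int_{-R}^{\xi_0}|\psi|\,d\xi$. By \eqref{sub} there are $v_j\to\infty$ such that $\psi(\cdot,v_j)\to0$ in $L^1(-R,\xi_0)$ and almost everywhere. For $-R\le\xi\le\xi_0$ and $v\ge R$,
\[
\psi(\xi,v)=\psi(\xi,v_j)-\frac14\int_v^{v_j}\!\!\int_{-R}^\xi F(r^{-1}\psi^2-r^{-3}\psi)\,d\xi'dv' .
\]
Summing \eqref{far} over $T=8^kv$, we see that the quadratic term contributes $O(1/v)$. Since $r^{-3}=O(v^{-3})$, Gronwall's inequality gives $n(v)\le C/v$, and then $|\psi|\le C/v$. The integrand is therefore at most $C(v')^{-2}|\psi|$. A second use of Gronwall's inequality gives $n(v)=0$.

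For $\xi\ge R$, the function $\psi(\xi,\cdot)\in C[-R,R]$ solves the analytic differential equation
\[
\p_\xi\psi(\xi,v)=\frac14\int_{-R}^vF(r^{-1}\psi^2-r^{-3}\psi)\,dv' .
\]
Continue it to its maximal interval $(\xi_-,\infty)$. By analyticity $\psi(\xi,R)=0$ on the whole interval, so
\begin{equation}\label{con}
\int_{-R}^RFr^{-1}\psi^2dv=\int_{-R}^RFr^{-3}\psi\,dv .
\end{equation}
It follows that $\|\p_\xi\psi\|_\infty\le\kappa(\xi)\|\psi\|_\infty$, where $\kappa=\frac12\int_{-R}^RFr^{-3}dv$ is integrable on $\R$. Thus $\xi_-=-\infty$, and $\psi$ converges uniformly as $\xi\to-\infty$, to a limit which is zero only if $\psi\equiv0$. On the other hand, \eqref{con} and the Cauchy--Schwarz inequality give $\int\psi^2dv=O(|\xi|^{-4})$. So $\psi=0$ for $\xi\ge R$. Hence $u=0$ for $t\ge R$, and the data vanish. \qed

\section{Interacting Waves In A Thin Zone}

From now on $p=2$, and the letters of Sections 3--5 are free to take new meanings. Consider \eqref{krus} for $1\le V\le3$ and $|U|\le1/10$. Let $a(UV)=e^{-r}r^{-3}$ and
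\[
y=c\int_0^Ua(3U')\,dU',\qquad s=(V-3)/c,\qquad s_0=-2/c,
\]
where $c$ is so large that the range of $y$ contains $[-4,4]$. After division by $a(3U)$ the equation becomes
\begin{equation}\label{N}
\cN\psi:=\cL\psi-a_3\psi^2=0,\qquad \cL=\p_y\p_s-(1+sa_1)\Delta-a_2,
\end{equation}
with smooth coefficients $a_i(y,s)$, $1+sa_1>0$ and $a_3>0$. We work on the boxes
\[
\cB(s_*)=[-3,1]\times[s_0,s_*]\times\Sp,\qquad s_0/2\le s_*\le0,
\]
with functions that remain smooth when extended by zero to $y<-3$ and to $s<s_0$. Fix a cut-off $\chi(y)$ equal to $0$ for $y\le-3$ and to $1$ for $y\ge-2$.

A zone is described by a small number $h>0$ and an integer $K\ge200$. We put
\[
A=h^K,\qquad\lambda=h^{-10},\qquad\tau=h^{20},\qquad\tau_-=h^{1/5},\qquad\sigma=s/\tau,\qquad M_K=1000(K+1).
\]
The zone itself is $-200\le\sigma\le0$. Constants may depend on $K$ but not on $h$.

\subsection{Four resonant frequencies}

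Let $Q(k,n,l)=kn-l^2$ and
\[
(c_1,c_2,c_3,c_4)=(0,1,2,\sqrt2),\qquad k_i=\prod_{j\ne i}(c_i-c_j)^{-1},\qquad\zeta_i=k_i(1,c_i^2,c_i).
\]
The vectors $\zeta_i$ are null for $Q$, any three of them are independent, and
\begin{equation}\label{res}
\sum_i\zeta_i=0,\qquad\sum_ik_i^{-1}=\sqrt2-3\ne0 .
\end{equation}
The numbers $Q_{ij}=Q(\zeta_i+\zeta_j)=k_ik_j(c_i-c_j)^2$ satisfy $Q_{12}+Q_{13}+Q_{23}=0$ and $Q_{12}/Q_{13}=1/\sqrt2$. Consequently
\begin{equation}\label{Gam}
\Gamma:=\frac1{Q_{12}}+\frac1{Q_{13}}+\frac1{Q_{23}}=-\frac{Q_{12}^2+Q_{13}^2+Q_{23}^2}{2Q_{12}Q_{13}Q_{23}}\ne0 .
\end{equation}
Also
\[
Q(\alpha_1\zeta_1+\alpha_2\zeta_2+\alpha_3\zeta_3)=\alpha_2(\alpha_1-\alpha_3)Q_{12}+\alpha_3(\alpha_1-\alpha_2)Q_{13}.
\]
By irrationality, the only null vectors in the lattice generated by the $\zeta_i$ are the integer multiples of $\zeta_1,\dots,\zeta_4$.

\subsection{Profiles and a parametrix}

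Choose two different axes of $\Sp$. For $\nu=1,2$ let $d_\nu$ be the distance to a pole of the $\nu$-th axis, so that $|\nabla d_\nu|=1$ away from both poles. Choose smooth real functions $\beta_\nu$ vanishing near these poles, with $\beta_1^4+\beta_2^4=1$. Let $\sigma_1=-50$, $\sigma_2=-150$, and
\[
\mathcal O_\nu=\{|\sigma-\sigma_\nu|\le24+4(y+3),\ \omega\in\operatorname{supp}\beta_\nu\}.
\]
These two sets are disjoint and lie in $-190\le\sigma\le-10$.

A \emph{profile} is a finite sum $\Psi=\sum_\zeta\Psi_\zeta e^{\mathrm i\Theta_\zeta}$ over the lattice, with $\Psi_{-\zeta}=\overline{\Psi_\zeta}$. For $\zeta=(k,n,l)\ne0$ the amplitude $\Psi_\zeta$ is supported in $\mathcal O_1\cup\mathcal O_2$, and
\[
\Theta_\zeta=\lambda(k\sigma+ny)+\lambda^2l\,d_\nu(\omega)\quad\text{on }\mathcal O_\nu,\qquad\Theta_0=0 .
\]
Profiles are multiplied by convolving their amplitudes. We write $\Psi=O(\delta)$ if the set of frequencies is independent of $h$ and
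\[
|\p_y^i\nabla^j\p_\sigma^l\Psi_\zeta|\le C_{ijl}\,\delta\,h^{-i-j-3l}\qquad\text{for all }i,j,l,\zeta .
\]
We write $\Psi=O_*(\delta)$ if the factor $h^{-i-j}$ can be omitted. As a function of $(y,s,\omega)$, a profile $\Psi=O(\delta)$ satisfies
\begin{equation}\label{cost}
\|\Psi\|_{C^m}\le C_m\delta h^{-30m}.
\end{equation}

Since $\tau=\lambda^{-2}$, the operator $\tau\cL$ acts on the amplitude of a frequency $\zeta\ne0$ as
\[
-\lambda^2Q(\zeta)+\mathrm i\lambda(k\p_y+n\p_\sigma)+\p_y\p_\sigma+P_\zeta .
\]
Here $P_\zeta$ is a differential operator in $\omega$ of order two, whose coefficients are bounded with all their derivatives. On the frequency $0$ it acts as $\p_y\p_\sigma-\tau((1+sa_1)\Delta+a_2)$. Write $\tau\cL=L_0+L_1$, where
\[
L_0=\begin{cases}
-\lambda^2Q(\zeta),&Q(\zeta)\ne0,\\
\mathrm i\lambda k(\p_y+c_i^2\p_\sigma),&0\ne\zeta\in\mathbb Z\zeta_i,\\
\p_y\p_\sigma,&\zeta=0 .
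\end{cases}
\]
Let $\rho(\sigma)$ be a bump of integral one, and $\langle R\rangle=\int R_0\,d\sigma$. In the three cases above, define $(GR)_\zeta$ to be respectively
\[
-\frac{R_\zeta}{\lambda^2Q(\zeta)},\qquad
\frac1{\mathrm i\lambda k}\int_0^\infty R_\zeta(y-y',\sigma-c_i^2y')\,dy',\qquad
\int_{-3}^y\int_{-\infty}^\sigma\big(R_0-\rho\langle R\rangle\big).
\]
Then
\begin{equation}\label{LG}
L_0GR=R-\rho\langle R\rangle .
\end{equation}
The operator $G$ commutes with $\p_y$ and with angular derivatives. It preserves the support condition, because $c_i^2\le4$. Its zero frequency part is supported in any $\sigma$-interval that contains the supports of $R_0$ and $\rho$.

Fix $\rho_0\in C_0^\infty(-2,-1)$ of integral one. We use two choices of $\rho$.
\begin{itemize}
\item The \emph{near} choice is $\rho=\rho_0(\sigma)$, for profiles supported in the zone. Then $G\chi L_1$ maps $O(\delta)$ to $O(h^6\delta)$.
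\item The \emph{far} choice is $\rho=(\tau/\tau_-)\rho_0(s/\tau_-)$, for profiles supported in $s\ge-2\tau_-$. Then $G\chi L_1$ maps $O_*(\delta)$ to $O_*(h^{1/5}\delta)$, and it still gains $h^6$ on nonzero frequencies.
\end{itemize}
Indeed, the gain is $\lambda^{-1}h^{-4}$ on nonzero frequencies. On the zero frequency it is $\tau h^{-2}$ in the near case, and $\tau$ times the length of the $\sigma$-interval in the far case. In both cases $G\chi\tau a_3$ preserves the corresponding class.

\subsection{The auxiliary waves}

Let $\varrho\in C_0^\infty(-1,1)$ have integral one, and let $\varrho_1\in C_0^\infty(-11,11)$ equal $1$ on $[-10,10]$. On $\mathcal O_\nu$ put
\[
f_1=A\beta_\nu\,\varrho\Big(\frac{\sigma-\sigma_\nu}{h^3}\Big),\qquad
f_i=A\beta_\nu\,\varrho_1(\sigma-\sigma_\nu-c_i^2y)\quad(i=2,3).
\]
The profile $W^{\rm in}=\sum_{i\le3}2\operatorname{Re}(f_ie^{\mathrm i\Theta_{\zeta_i}})$ is $O_*(A)$ and satisfies $L_0W^{\rm in}=0$. We call its terms the \emph{pumps}.

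\begin{lem}\label{pump}
There are a profile $W=\chi W^{\rm in}+O_*(hA)$, supported in $-2\tau_-\le s\le-10\tau$, and a function $D=\tau_-^{-1}\rho_0(s/\tau_-)\,d(y,\omega)$ with $d=O_*(A^2)$, such that
\[
\cR_W:=\cN W-D\qquad\text{satisfies}\qquad\|\cR_W\|_{C^3(y\ge-1)}\le Ch^{M_K}.
\]
For $\sigma\le-190$ we have $|\p_y^i\nabla^j\p_s^lW|\le C_{ijl}A^2\tau_-^{-l}$.
\end{lem}

\begin{proof}
Use the far choice of $\rho$. Let $\cF(W)=-L_1W+\tau a_3W^2$, and define
\[
W^0=0,\qquad W^{n+1}=\chi W^{\rm in}+G\chi\cF(W^n).
\]
By induction $W^{n+1}-W^n=O_*(h^{n/5}A)$. The zero frequency of $W^n$ is $O_*(A^2)$, since it is at least quadratic in the pumps. By \eqref{LG}, for $y\ge-2$,
\[
\tau\cN W^{n+1}=\cF(W^n)-\cF(W^{n+1})-\rho\langle\cF(W^n)\rangle .
\]
Take $W=W^{n+1}$ and $d=-\langle\chi\cF(W^n)\rangle$, with $n$ large in terms of $K$. The bound on $\cR_W$ follows from \eqref{cost}. For $\sigma\le-190$ only the zero frequency is present, and
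\[
\p_s\p_yW^{n+1}=\chi\big((1+sa_1)\Delta W^n+a_2W^n+a_3(W^n)^2\big)-\tau_-^{-1}\rho_0(s/\tau_-)\langle\chi\cF(W^n)\rangle .
\]
This gives the last assertion by induction on $n$.
\end{proof}

\subsection{Cancelling a given error}

The next lemma is the heart of the construction. In the presence of $W$, any sufficiently small slowly varying source can be cancelled without leaving the zone.

\begin{lem}\label{control}
Let $b$ and $\tau E$ be real functions on $-199\le\sigma\le-1$ which are $O(A^8)$ as profiles of frequency zero. Assume that $E$ extends smoothly by zero. Then there is a profile $Z=O(A^4)$, supported in $-199\le\sigma\le-1$, such that
\[
\cR_Z:=\cL Z-a_3\big(2(W+b)Z+Z^2\big)+E\qquad\text{satisfies}\qquad\|\cR_Z\|_{C^3(y\ge-1)}\le Ch^{M_K}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: the fourth wave.} Let $\varphi(y,\omega)$ be a real function on $[-1,1]\times\Sp$. Extend it in $y$ to a function $\tilde\varphi$ supported in $|y|\le3/2$, by a fixed linear operator that is bounded on every $C^m$ \cite{See}. With $a_*(y)=a_3(y,0)$ put
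\[
H=a_*^{-2}\p_y(\tilde\varphi/a_*),\qquad
f_4=\mathrm i\beta_\nu H\Big(y-\frac{\sigma-\sigma_\nu}2,\omega\Big)\quad\text{on }\mathcal O_\nu .
\]
The \emph{signal} $Z^{\rm in}=2\operatorname{Re}(f_4e^{\mathrm i\Theta_{\zeta_4}})$ satisfies $L_0Z^{\rm in}=0$, and it is $O(\delta/h)$ if $\varphi=O(\delta)$.

Use the near choice of $\rho$. For $\varphi=O(hA^4)$ define
\begin{gather*}
Z^0=0,\qquad Z^{n+1}=\chi Z^{\rm in}+G\chi\cF(Z^n),\\
\cF(Z)=-L_1Z+\tau a_3\big(2(W+b)Z+Z^2\big)-\tau E .
\end{gather*}
Then $Z^{n+1}-Z^n=O(h^nA^4)$. For $Z=Z^{n+1}$ and $y\ge-2$,
\[
\tau\cR_Z=\cF(Z^n)-\cF(Z^{n+1})-\rho_0\,d[\varphi],\qquad d[\varphi]:=\langle\cF(Z^n)\rangle .
\]
Fix $n$ large in terms of $K$. It remains to make $d[\varphi]$ smaller than any given power of $h$ on $|y|\le1$.

We claim that, for $\varphi,\varphi'=O(hA^4)$ with $\varphi-\varphi'=O(\delta)$,
\begin{equation}\label{key}
d[\varphi]-d[\varphi']=\theta(\varphi-\varphi')+O(h|\theta|\delta)\ \text{ on }|y|\le1,
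\qquad\theta=16\,\Gamma(\sqrt2-3)h^{93}A^3 .
\end{equation}
Granting this, let $\varphi_0=0$ and $\varphi_{i+1}=\varphi_i-\theta^{-1}d[\varphi_i]$. Since $d[0]=O(A^8)$ and $K\ge200$, all $\varphi_i$ are $O(hA^4)$ and $d[\varphi_i]=O(h^iA^8)$. Finitely many steps then prove the lemma.

\emph{Step 2: negligible terms.} Expand the iterations that define $W$ and $Z$. This writes $d[\varphi]$ as a finite sum of multilinear expressions in the pumps, the signal, $b$ and $\tau E$. The size of each expression is at most the product of the sizes of its arguments. Every term of $d[\varphi]-d[\varphi']$ contains the signal of $\varphi-\varphi'$, which is $O(\delta/h)$. If the term also contains another signal, or $b$, or $E$, or at least four pumps, then it is $O(A^4\delta/h)$. This is admissible in \eqref{key}.

The remaining terms contain one signal and at most three pumps, and their frequencies add up to zero. These frequencies must therefore be $\zeta_1,\dots,\zeta_4$, or the negatives of all four. Such a term contains three factors $\tau a_3$. A sum of two of the frequencies is not null, so $G$ gains $\lambda^{-2}$ on it. A sum of three is null and nonzero, so $G$ gains $\lambda^{-1}$. Hence the term is $O(\tau^3\lambda^{-3}A^3\delta/h)$. It gains a further $h^6$ if it contains $L_1$, or if its last multiplication joins two pairs. In those cases it is $O(h^{95}A^3\delta)$, which is again admissible. For the same reason we may replace $a_3$ by $a_*$.

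\emph{Step 3: the main term.} Let $f_4$ now correspond to $\varphi-\varphi'$. We omit the factors $\chi$ for the moment. The pair $\{j,l\}$ produces the amplitude
\[
-\frac{2\tau a_*f_jf_l}{\lambda^2Q_{jl}}
\]
at the frequency $\zeta_j+\zeta_l$. Complementary pairs have the same $Q_{jl}$, by \eqref{res}. So the three waves other than the $i$-th produce an amplitude $\Psi_i$ at the frequency $-\zeta_i$, with
\[
-\mathrm i\lambda k_i(\p_y+c_i^2\p_\sigma)\Psi_i=-4\Gamma\tau^2\lambda^{-2}a_*^2\prod_{j\ne i}f_j .
\]
Since $(\p_y+c_i^2\p_\sigma)f_i=0$,
\[
\int f_i\Psi_i\,d\sigma=\frac{4\Gamma\tau^2}{\mathrm i\lambda^3k_i}\int_{-3}^ya_*^2\int f_1f_2f_3f_4\,d\sigma\,dy' .
\]
The product $f_1f_4$ vanishes for $y'\le-2$, which justifies the omission of $\chi$. The contribution to $d[\varphi]-d[\varphi']$ is $2\tau a_*\sum_i\int f_i\Psi_i\,d\sigma$ plus its complex conjugate, that is,
\begin{equation}\label{quartic}
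16\,\Gamma\Big(\sum_ik_i^{-1}\Big)\tau^3\lambda^{-3}\,a_*\int_{-3}^ya_*^2\int\operatorname{Im}(f_1f_2f_3f_4)\,d\sigma\,dy' .
\end{equation}
On the support of $f_1f_4$ we have $f_2=f_3=A\beta_\nu$. As $\beta_1^4+\beta_2^4=1$,
\[
\int\operatorname{Im}(f_1f_2f_3f_4)\,d\sigma
=A^3\int\varrho(\sigma/h^3)H(y'-\sigma/2,\omega)\,d\sigma
=A^3h^3\big(H(y',\omega)+O(h\delta)\big).
\]
Finally $a_*\int_{-3}^ya_*^2H\,dy'=\varphi-\varphi'$ for $|y|\le1$. So \eqref{quartic} equals $\theta(\varphi-\varphi')+O(h|\theta|\delta)$, and $\theta\ne0$ by \eqref{Gam}. This proves \eqref{key}.
\end{proof}

\section{Proof For Theorem \ref{t3}}

We construct a source $S$ that vanishes for $y$ near $0$, such that the retarded solution of $\cN\psi=S$ is flat at $s=0$.

\subsection{Two standard tools}

The principal part of $\cL$ is that of a wave operator, and $y$ and $s$ increase towards the future. By the energy estimate, the retarded inverse of $\cL$ maps $H^m(\cB(s_*))$ to $H^{m+1}(\cB(s_*))$, uniformly in $s_*$. Moreover $H^3\subset L^\infty$ and $\|\psi^2\|_{H^m}\le C_m\|\psi\|_{L^\infty}\|\psi\|_{H^m}$. Thus, if $S$ is smooth and small in $H^3$, the equation $\cN\psi=S$ has a unique smooth retarded solution, and
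\begin{equation}\label{tame}
\|\psi\|_{H^m}\le C_m\|S\|_{H^m}\quad(m\ge3),\qquad
\|\psi-w\|_{H^3}\le C\|S-\cN w\|_{H^3}
\end{equation}
for every $w$ that is small in $H^3$. The solution on $\cB(s_*)$ depends only on the source there.

Given $m$, let $\Pi_h$ be the spectral projection onto $-\Delta\le h^{-2}$, followed by convolution in $(y,s)$ at scale $h$. We take a kernel supported in the positive quadrant, with integral one and vanishing moments of orders $1,\dots,m$. Then $\Pi_h$ acts on our functions on $\cB(s_*)$, and
\begin{equation}\label{smooth}
\|\Pi_he\|_{C^i}\le C_ih^{-i}\|e\|_{H^3},\qquad\|e-\Pi_he\|_{H^4}\le Ch^{m-4}\|e\|_{H^m}.
\end{equation}

\subsection{The parameters}

Let $h_{j+1}=h_j^{100}$ for $j\ge0$. Let $K_j\ge200$ be integers tending to infinity, with $K_j\le K_{j+1}\le K_j+1$. The objects of Section 6 for $(h_j,K_j)$ are denoted by $A_j,\tau_j,W_j,D_j$. Note that $\tau_-$ for the $j$-th zone equals $\tau_{j-1}$, so $D_{j+1}$ is supported in the $j$-th zone. Put
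\[
M_j=M_{K_j},\qquad m_j=2M_j+200,\qquad\cB_j=\cB(-195\tau_j).
\]
All constants that occur in the $j$-th step below are bounded in terms of $K_j$. That step therefore works as soon as $h_j\le h(K_j)$, for some positive function $h(K)$. We choose $K_0$ first, then $h_0\le h(K_0)$, and we let $K_j$ increase so slowly that $h_j\le h(K_j)$ for all $j$.

\subsection{The first step}

The defect $D_1$ is removed near $y=0$ by backscattering. This is the only place in the construction where the curvature is needed.

Let $E$ be supported in $s_0/2\le s\le-\tau_0$, and fix an integer $n_*$. Choose $\rho_0',\dots,\rho'_{n_*-1}\in C_0^\infty(1,2)$ with $\int V^i\rho'_n\,dV=\delta_{in}$ for $i,n<n_*$, and put $\psi_0=\sum_n\rho'_n(V)\gamma_n(\omega)$. Solve \eqref{rec}, with the source $a(3U)E$, for coefficients $\psi_1,\dots,\psi_{n_*}$ that vanish for $s\ge-\tau_0$. The operators $C_n(-\Delta)$ are invertible. By Lemma \ref{mom}, the functions $\gamma_n$ can therefore be chosen successively so that each $\psi_{n+1}$ also vanishes near $V=1$. Set $JE=\chi\sum_n\psi_nU^n$.

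The operator $J$ is linear, $JE$ vanishes for $s\ge-\tau_0$, and $\cL JE-E$ vanishes to order $n_*$ at $y=0$. The same construction applies to any $E$ supported in $s_0<s\le-\tau_0$. It loses a fixed number of derivatives in $(y,\omega)$ and none in $s$. Hence $J$ preserves, up to constants, the bounds
\begin{equation}\label{class0}
|\p_y^i\nabla^j\p_s^lE|\le C_{ijl}\,\delta\,\tau_0^{-l}.
\end{equation}
By Lemma \ref{pump}, $D_1$ and $W_1$ satisfy \eqref{class0} for $s\le-\tau_0$ with $\delta=A_1^2/\tau_0$. Iterate the map
\[
Z\mapsto J\big(a_3(2W_1Z+Z^2)-D_1\big),
\]
starting from $0$. Each step gains a factor $A_1^2/\tau_0$.

Let $\chi_0(y)$ be a cut-off at scale $h_0$, equal to $1$ for $|y|\le h_0$ and to $0$ for $|y|\ge2h_0$. Take $n_*$ and the number of iterations large in terms of $K_0$. We obtain a function $Z_0$, vanishing for $s\ge-\tau_0$ and satisfying \eqref{class0} with $\delta=A_1^2/\tau_0$, such that
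\begin{equation}\label{start}
\cR_{Z_0}:=\cL Z_0-a_3(2W_1Z_0+Z_0^2)+D_1\qquad\text{satisfies}\qquad\|\chi_0\cR_{Z_0}\|_{H^3}\le Ch_0^{M_0}.
\end{equation}

\subsection{The induction}

Let $\chi_1(y)$ equal $0$ for $y\le-1$ and $1$ for $y\ge-1/2$. The profiles $Z_1,Z_2,\dots$ will be given by Lemma \ref{control}. Once $Z_1,\dots,Z_{j-1}$ are known, let $\psi^{(j)}$ be the retarded solution of $\cN\psi^{(j)}=S_j$, where
\[
S_j=(1-\chi_0)\cR_{Z_0}+(1-\chi_1)\Big(\sum_{i=1}^j\cR_{W_i}+\sum_{i=1}^{j-1}\cR_{Z_i}\Big).
\]
By \eqref{cost} and \eqref{class0}, each term of index $i\ge0$ in $S_j$ has $C^m$ norm at most
\begin{equation}\label{src}
C(m,K_i)\,h_i^{K_i-30m-60}.
\end{equation}
We include in the definition of $h(K)$ the requirement $C(m,K)\le1/h$ for $m\le K$. Then $S_j$ is small in $H^3$. On $\cB_j$, derivatives of $W_j$ cost only $\tau_{j-1}^{-1}$, by Lemma \ref{pump}. So \eqref{tame} gives
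\begin{equation}\label{high}
\|\psi^{(j)}\|_{H^m(\cB_j)}\le C'(m,K_j)\,h_{j-1}^{-30m}\qquad(m\ge3).
\end{equation}

We prove by induction that there is a function $w_j$ on $\cB_j$, equal to $W_j$ for $s\ge-\tau_{j-1}$, such that $e_j=\psi^{(j)}-w_j$ satisfies
\begin{equation}\label{ind}
\|e_j\|_{H^3(\cB_j)}\le A_j^9,\qquad\|e_j\|_{H^{m_j}(\cB_j)}\le h_j^{-m_j/2}.
\end{equation}

For $j=1$ take $w_1=W_1+Z_0$. Then $\cN w_1-S_1=\chi_0\cR_{Z_0}+\chi_1\cR_{W_1}$. Since $A_1^9=h_0^{900K_1}$, the first bound follows from \eqref{start}, Lemma \ref{pump} and \eqref{tame}. The second follows from \eqref{high} and \eqref{class0}.

Assume \eqref{ind}, and write $h=h_j$ and $\sigma=s/\tau_j$. Let $\vartheta(\sigma)$ equal $1$ for $\sigma\le-199$ and $0$ for $\sigma\ge-198$. Put
\[
\tilde e=\Pi_he_j,\qquad B(e)=\vartheta_s\,e_y+a_3\vartheta(1-\vartheta)e^2,
\]
with $m=m_j$ in \eqref{smooth}. By \eqref{smooth} and Lemma \ref{pump}, the functions
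\[
b=\vartheta\tilde e+W_{j+1},\qquad E=B(\tilde e)+D_{j+1}
\]
satisfy the assumptions of Lemma \ref{control}. Let $Z_j$ be the resulting profile. On $\cB_{j+1}$ define
\[
w_{j+1}=\begin{cases}
\psi^{(j)},&\sigma\le-199,\\
W_j+\vartheta e_j+Z_j+W_{j+1},&\sigma\ge-200 .
\end{cases}
\]
The two expressions agree on the overlap. Also $w_{j+1}=W_{j+1}$ for $s\ge-\tau_j$.

For $\sigma\le-199$ we have $\cN w_{j+1}=S_j=S_{j+1}$. For $-200\le\sigma\le-198$ we have $\cN\psi^{(j)}-\cN W_j=-\chi_1\cR_{W_j}$. Hence, in the zone,
\[
\cN(W_j+\vartheta e_j)=\cR_{W_j}-\vartheta\chi_1\cR_{W_j}+B(e_j).
\]
The supports of $W_j+\vartheta e_j$ and $W_{j+1}$ are disjoint. The definition of $\cR_{Z_j}$ therefore gives
\begin{align*}
\cN w_{j+1}-S_{j+1}={}&\chi_1\big((1-\vartheta)\cR_{W_j}+\cR_{Z_j}+\cR_{W_{j+1}}\big)\\
&+B(e_j)-B(\tilde e)-2a_3\vartheta(e_j-\tilde e)Z_j .
\end{align*}
The first line is $O(h^{M_j})$ in $H^3$, by Lemmas \ref{pump} and \ref{control}. By \eqref{smooth} and \eqref{ind}, the $H^3$ norm of the second line is at most
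\[
C\tau_j^{-4}\|e_j-\tilde e\|_{H^4}\le Ch^{m_j/2-84}\le h^{M_j}.
\]
Now \eqref{tame} yields
\[
\|e_{j+1}\|_{H^3}\le Ch^{M_j}\le h^{900K_{j+1}}=A_{j+1}^9 .
\]
For the high norm let $m=m_{j+1}$, and write $\vartheta e_j=\vartheta(\psi^{(j)}-W_j)$ in the zone. By \eqref{high}, \eqref{cost} and Lemma \ref{pump}, both $w_{j+1}$ and $\psi^{(j+1)}$ are $O(h^{-30m})$ in $H^m(\cB_{j+1})$. This is less than $h^{-50m}=h_{j+1}^{-m/2}$, and the induction is complete.

\subsection{Passage to the limit}

By \eqref{src} and $K_j\to\infty$, the sources $S_j$ converge in $C^\infty(\cB(0))$ to a function $S$, which vanishes for $|y|\le h_0$. Let $\psi\in C^\infty(\cB(0))$ be the retarded solution of $\cN\psi=S$. Then $\psi=\psi^{(j)}$ for $s\le-199\tau_j$.

At $s=-200\tau_j$ we have $\psi=W_j+e_j$, so $|\psi|\le h_j^{K_j}$ there. This tends to zero faster than every power of $\tau_j$. Hence $\psi$ vanishes to infinite order at $s=0$, and its extension by zero to $s>0$ is smooth. We have obtained a smooth solution of \eqref{krus} in a region $\{|U|\le U_0,\ V>0\}$, supported in $1\le V\le3$.

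Choose $t_0$ with $3e^{-t_0}\le U_0$. Since $U=-Ve^{-t}$, the function $u=\psi/r$, extended by zero outside $1\le V\le3$, is a smooth solution of $\Box_{g_S}u=u^2$ on $[t_0,\infty)\times\Sigma$. At time $t_0$ it is supported in
\[
-t_0\le r^*\le-t_0+2\ln3,
\]
which is a compact subset of $\{2M<r<2M+\delta\}$ for large $t_0$.

For $-190\tau_1\le s\le-10\tau_1$ and $|y|\le1$ we have $\psi=W^{\rm in}+O(h_1A_1)$, where $W^{\rm in}$ consists of the pumps of the first zone. So $\psi$ is not identically zero on any level set of $y$ with $|y|\le1$. Thus $u\not\equiv0$, and by uniqueness its data at time $t_0$ are nonzero.

Finally, take $K_0\ge30(N+4)+200$. By \eqref{src} and \eqref{tame}, $\|\psi\|_{H^{N+4}}\to0$ as $h_0\to0$. The vector fields $\p_t=\frac12(V\p_V-U\p_U)$ and $\p_{r^*}=\frac12(V\p_V+U\p_U)$ have smooth coefficients on $\cB(0)$. So the $C^N$ norms of the data are less than $\delta$ when $h_0$ is small. A translation in time completes the proof. \qed

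\end{document}
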